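\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Divide}{\textsc{Divide}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{len}}

\title{Computing the Weighted Edit Distance of\\ Run-Length Encoded Strings in $n^{5/2+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weighted edit distance compares two strings under symbol-dependent costs for insertion, deletion and substitution. For run-length encoded strings, the unit-cost distance can be computed in time nearly quadratic in the number of runs. For general costs, the known time bounds are at least linear in the length of an uncompressed string, which may be exponential in the input size.

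We remove this dependence. For two strings of at most $n$ runs and arbitrary costs, we compute the exact distance deterministically in $n^{5/2+o(1)}$ time. For bounded integer costs the time is $n^{2+o(1)}$. Following the approach of Buchin, Nusser and Wong to Continuous Dynamic Time Warping, we propagate whole functions through a grid and group them by the routes of their optimal paths.

We also account for the exponent $5/2$. Lowering it by $\delta\le 1/2$, even for metric costs, gives an $\Oh(N^{3-6\delta/5})$ time algorithm for detecting a negative triangle in a graph with $N$ nodes.
\end{abstract}

\section{Introduction}

Long repetitions of a single symbol are common in scanned images, quantised signals and logs of slowly changing states. Run-length encoding stores each maximal repetition, or \emph{run}, as a symbol and a count. The encoding can be exponentially shorter than the string, so one would like to compare encoded strings without expanding them.

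The standard measure for such a comparison is the edit distance. In the definition of Wagner and Fischer~\cite{WF}, the cost of an insertion, deletion or substitution depends on the symbols involved. This matters when some symbols are more alike than others, as with grey levels or amino acids. We call this the \emph{weighted edit distance}.

For unit costs, run-length encoded inputs are well understood. Clifford et al.~\cite{CGKMU} compute the distance between strings with $m$ and $n$ runs in $\Oh(mn\log(mn))$ time. For general costs, the best bound we know of for strings $X$ and $Y$ with $m$ and $n$ runs is $\Oh(\min\{m|Y|,n|X|\})$, due to Huang, Liu and Wang~\cite{HLW}. To our knowledge, it has remained open whether the problem can be solved in time polynomial in the size of the encodings.

The difficulty shows in the dynamic programming table, which the runs divide into rectangular cells. Along a cell boundary the table is piecewise linear. Under unit costs its slopes are $-1$, $0$ and $1$. Under general costs they are alternating sums of the costs met along a path. A cell may also create a new piece at many breakpoints at once, so a naive count gives only an exponential bound.

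Buchin, Nusser and Wong~\cite{BNW} overcame a similar obstacle for Continuous Dynamic Time Warping. They group boundary points by the combinatorial type of their optimal paths. Since optimal paths do not cross, each cell adds only a constant number of groups, and within a group the function stays simple. We carry this idea over to strings, where it leads to a polynomial bound. We then show how to avoid almost all of the work of moving each group through each cell. For $m\le n$, our results are as follows.

\begin{itemize}
\item The weighted edit distance can be computed in $m\,n^{3/2+o(1)}$ time, whatever the costs and run lengths. If the costs are integers bounded by $\Delta$, it can also be computed in $\Delta^3m\,n^{1+o(1)}$ time (Theorem~\ref{thm:main}).
\item Detecting a negative triangle on $N$ nodes reduces to one instance with $\Oh(N^{6/5})$ runs and metric costs (Theorem~\ref{thm:lower}).
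\end{itemize}

If negative triangle detection requires $N^{c-o(1)}$ time for some $c>12/5$, then our problem requires $n^{5c/6-o(1)}$ time, and is polynomially harder than its unit-cost version. The case $c=3$ corresponds to the All-Pairs Shortest Paths (APSP) hypothesis~\cite{VW} and matches our upper bound. For constant $\Delta$, the exponent $2$ is optimal under the Strong Exponential Time Hypothesis~\cite{BI}.

\subsection{Related work}

Bunke and Csirik~\cite{BC} gave an $\Oh(m|Y|+n|X|)$ time algorithm for unit-cost insertions and deletions. Apostolico, Landau and Skiena~\cite{ALS} improved this to $\Oh(mn\log(mn))$. With unit-cost substitutions, Arbell, Landau and Mitchell~\cite{ALM} obtained $\Oh(m|Y|+n|X|)$. Chen and Chao~\cite{CC} then gave the first bound in terms of the runs alone, $\Oh(mn^2)$, which was improved in~\cite{CGKMU}. Boneh et al.~\cite{BGMW} reached near-quadratic time for Dynamic Time Warping of run-length encoded strings. Their measure allows arbitrary symbol distances, but all moves inside a cell have the same cost, which is not so here.

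For general edit costs, M\"akinen, Navarro and Ukkonen~\cite{MNU} and Crochemore, Landau and Ziv-Ukelson~\cite{CLZ} obtained $\Oh(m|Y|+n|X|)$, before the improvement in~\cite{HLW}. See~\cite{HKW} for recent work on run-length encoded alignment. Recent subquadratic algorithms for metric costs~\cite{DKK,MTW} are approximate and are measured in the uncompressed length. Cassis, Kociumaka and Wellnitz~\cite{CKW} used APSP to separate general from unit costs when the parameter is the distance. We prove an analogous separation when the parameter is the number of runs.

Besides~\cite{BNW}, we use several known ideas. Letting only the best route at a corner branch is the ``one angle, one split'' rule of Chen and Han~\cite{CH}, which Cheng and Jin~\cite{CJ} extended to convex distance functions. Solving for half of the candidates in order to discard most of the others is familiar from matrix searching~\cite{SMAWK} and minimum spanning trees~\cite{KKT}. To evaluate a route, we use threshold decomposition in the manner of~\cite{Hochbaum,KLST}, and weighted-median pivots as in~\cite{JM}.

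\section{Preliminaries}

Let $X$ have $m$ runs, with symbols $a_i$ and lengths $p_i$. Let $Y$ have $n$ runs, with symbols $b_j$ and lengths $q_j$. We assume $m\le n$ and $n\ge4$. The costs $\mathrm{del}(a)$, $\mathrm{ins}(b)$ and $\mathrm{sub}(a,b)$ are non-negative integers that can be looked up in constant time. They need not form a metric. We use a word RAM in which a cost or a string length fits in a word. Every number we compute is an integer of $\Oh(1)$ words, or a ratio of two such integers.

An \emph{alignment} is a sequence of pairs of positions in $X$ and $Y$, strictly increasing in both coordinates. It pays $\mathrm{sub}$ for each pair, $\mathrm{del}$ for each unpaired symbol of $X$, and $\mathrm{ins}$ for each unpaired symbol of $Y$. The weighted edit distance is the minimum cost of an alignment. Define the \emph{gain} of pairing a symbol of run $i$ with a symbol of run $j$ as
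\[
g_{ij}=\max\{0,\ \mathrm{del}(a_i)+\mathrm{ins}(b_j)-\mathrm{sub}(a_i,b_j)\}.
\]
Let $\OPT$ be the maximum total gain of an alignment. The distance equals
$\sum_i p_i\,\mathrm{del}(a_i)+\sum_j q_j\,\mathrm{ins}(b_j)-\OPT$, so it suffices to compute $\OPT$.

\subsection{Parameter space under the edit distance}

The runs of $X$ divide $[0,|X|]\times[0,|Y|]$ into columns, and the runs of $Y$ divide it into rows. We identify columns and rows with their runs. Column $i$ and row $j$ meet in the \emph{cell} $B=(i,j)$, whose gain is $g_B=g_{ij}$. Its left and bottom sides are its \emph{input sides}, and its top and right sides are its \emph{output sides}. A horizontal side belongs to its column and a vertical side to its row. We identify a point on a side with its distance $u$ from the left or lower end.

\begin{definition}[track, route]
A step is a cell together with one input side and one output side. A track is a sequence of steps in which each output side is the next input side. A route is a track, possibly empty, that starts at the bottom side of cell $(1,1)$. Its open run is the run of the side at which it ends. A route enters a cell if it ends at an input side of that cell.
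\end{definition}

We write $\sigma T$ for the route $\sigma$ followed by the track $T$.

\begin{definition}[gain function]\label{def:gain}
For a route $\sigma$ and a point $u$ on its last side, $F_\sigma(u)$ is the maximum of $\sum_B g_B\zeta_B$ over reals $\zeta_B\ge0$ indexed by the cells of $\sigma$. The constraints are that the $\zeta_B$ in each run sum to at most its length, where the length of the open run is taken to be $u$.
\end{definition}

\begin{lemma}\label{lem:formula}
$\OPT$ is the maximum of $F_\sigma(p_m)$ over the routes $\sigma$ that end at the top side of cell $(m,n)$.
\end{lemma}

\begin{proof}
The cells used by an alignment form a chain in the coordinatewise order, so they lie on such a route. Counting the pairs in each cell gives a feasible $\zeta$.

Conversely, the constraint matrix is the incidence matrix of a bipartite graph, so some optimal $\zeta$ is integral. Visit the cells of the route in order. In cell $B$, pair the first $\zeta_B$ unused symbols of its column with the first $\zeta_B$ unused symbols of its row. This is an alignment with the same gain.
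\end{proof}

\subsection{Properties of the parameter space}

We order the points on the input sides of a cell by increasing $x-y$, and likewise the points on its output sides. The left side thus comes before the bottom side. The top right corner, which we call \emph{the corner} of the cell, is the last point of the top side and the first point of the right side.

For points $z,z'$ of a cell $B$ with $z'-z=(d_x,d_y)$, let $h(z,z')=g_B\min\{d_x,d_y\}$ if $d_x,d_y\ge0$, and $h(z,z')=-\infty$ otherwise. For a route $\sigma$ that enters $B$ and a point $z'$ on an output side, put
\begin{equation}\label{eq:rec}
F^B_\sigma(z')=\max_z\ \bigl(F_\sigma(z)+h(z,z')\bigr),
\end{equation}
where $z$ ranges over the last side of $\sigma$.

\begin{observation}
On each output side, $F^B_\sigma$ is the gain function of the one-step extension of $\sigma$ to that side.
\end{observation}

\begin{proof}
By symmetry, suppose that $\sigma$ enters from below. Let $B$ have width $p$ and height $q$. By Definition~\ref{def:gain}, the gain functions on the top and right sides are
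\[
\max_{0\le\zeta\le\min\{u,q\}}\bigl(F_\sigma(u-\zeta)+g_B\zeta\bigr)
\qquad\text{and}\qquad
\max_{0\le\zeta\le\min\{u,p\}}\bigl(F_\sigma(p-\zeta)+g_B\zeta\bigr).
\]
Formula~\eqref{eq:rec} also allows entry points further to the left. These increase neither $h$ nor the non-decreasing function $F_\sigma$.
\end{proof}

Next we define an order $\prec$ on routes, recursively. Among the routes that enter a cell, those ending at its left side precede those ending at its bottom side. Their extensions to each output side inherit this order. The following lemma plays the role of the non-crossing lemma in~\cite{BNW}.

\begin{lemma}\label{lem:order}
If $\sigma\prec\tau$ enter $B$, then $F^B_\tau-F^B_\sigma$ is non-decreasing along the output sides of $B$.
\end{lemma}

\begin{proof}
We use induction over the cells. Let the output point $z_1$ come before the output point $z_2$. Choose $v$ and $w$ with
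\[
F^B_\sigma(z_2)=F_\sigma(v)+h(v,z_2),\qquad F^B_\tau(z_1)=F_\tau(w)+h(w,z_1).
\]
We must show that $F^B_\sigma(z_1)+F^B_\tau(z_2)$ is at least the sum of these two values.

Suppose first that $v$ equals $w$ or comes before it. Then the segments $vz_2$ and $wz_1$ meet in a point $o$. The function $h$ is additive along each segment, and it satisfies $h(z,z')\ge h(z,o)+h(o,z')$. Hence $h(v,z_1)+h(w,z_2)\ge h(v,z_2)+h(w,z_1)$, and the claim follows.

Otherwise $w$ comes strictly before $v$, so the two routes end at the same side. By induction, $F_\sigma(w)+F_\tau(v)\ge F_\sigma(v)+F_\tau(w)$. The claim follows by using the entry point $w$ for $F^B_\sigma(z_1)$ and the entry point $v$ for $F^B_\tau(z_2)$.
\end{proof}

For routes ending at the same side, we say that $\sigma$ \emph{beats} $\tau$ at $z$ if $F_\sigma(z)>F_\tau(z)$, or if the values are equal and $\sigma\prec\tau$. Routes that enter a cell $B$ are compared on its output sides in the same way, using $F^B$. Lemma~\ref{lem:order} and formula~\eqref{eq:rec} give the two parts of the next observation.

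\begin{observation}\label{obs:beats}
\emph{(a)} If $\sigma\prec\tau$, then $\sigma$ beats $\tau$ on a closed initial part of their domain, possibly empty, and $\tau$ beats $\sigma$ on the rest.

\emph{(b)} Let $\sigma$ and $\tau$ end at the same input side of $B$. If $\sigma$ beats $\tau$ at a point attaining the maximum for $F^B_\tau(z')$, then $\sigma$ beats $\tau$ at $z'$. In particular, if $\sigma$ beats $\tau$ everywhere on their side, then $\sigma T$ beats $\tau T$ everywhere, for every track $T$ starting at that side.
\end{observation}

\section{Algorithm}

We compute the upper envelope of the gain functions by propagating lists of routes. As in~\cite{BNW}, the number of routes grows additively, so $\Oh(mn)$ of them suffice at any time. However, each route passes through up to $2n$ cells, and we cannot afford to handle it in every one.

We therefore move routes through large rectangles of cells at once. Only a few routes branch inside a rectangle, and once those are known, the tracks of all the others are determined. We find a small set containing the branching routes by first solving the problem for every second route. Most false positives in this set are charged to routes that disappear from the envelope.

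Section~\ref{sec:dp} defines the subproblems. Sections~\ref{sec:base} and~\ref{sec:prop} solve them, and Sections~\ref{sec:time} and~\ref{sec:count} bound the running time. Three proofs are postponed to Section~\ref{sec:proofs}. The lower bound is in Section~\ref{sec:lower}.

\subsection{Dynamic program}\label{sec:dp}

A \emph{window} $W$ is a rectangle of cells, and $|W|$ is its number of cells. Its input sides are the cell sides on its left and bottom boundaries. Its output sides are those on its top and right boundaries.

A \emph{family} $S$ for $W$ is a set of routes ending at input sides of $W$. It is sorted by side, in the direction of increasing $x-y$, and then by $\prec$. A \emph{descendant} of $S$ is a route $\sigma T$, where $\sigma\in S$ and $T$ is a possibly empty track in $W$. We call $\sigma$ its \emph{origin}.

\begin{definition}[visible, champion, owner, lost]
A descendant of $S$ is visible if, at some point of its last side, it beats all other descendants ending there. The champion of a cell is the descendant that enters the cell and beats all other such descendants at the corner. Its origin is the owner of the cell. A member of $S$ is lost if it has no visible descendant on an output side of $W$. The number of lost members is $\lambda(W,S)$.
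\end{definition}

A cell entered by no descendant has no champion. To \emph{solve} $(W,S)$ is to find the owners of the cells and, for each output side of $W$, the sorted list of visible routes with their origins.

\begin{observation}\label{obs:mono}
\emph{(a)} If $\sigma T$ is visible or a champion, where $\sigma\in S$, then $\sigma T_0$ is visible for every prefix $T_0$ of $T$.

\emph{(b)} Let $S'\subseteq S$. A descendant of $S'$ that is visible, or a champion, for $S$ has the same property for $S'$. In particular, $\lambda(W,S')\le\lambda(W,S)$.
\end{observation}

Part (a) follows from Observation~\ref{obs:beats}(b), and part (b) holds because $S'$ has fewer descendants.

We access tracks through three \emph{operations}. \emph{Concatenation} builds a track from two given tracks, which remain available. \emph{Evaluation} returns $F_\sigma(u)$. \emph{Intersection} takes routes $\sigma\prec\tau$ on the same side and returns the last point at which $\sigma$ beats $\tau$, if there is one. We also count the creation of a single step, or a constant amount of bookkeeping, as an operation.

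\begin{lemma}\label{lem:ops}
Tracks can be represented so that each operation takes $\Oh(\sqrt n\log^3n)$ time. If all costs are at most $\Delta$, for an integer $\Delta\ge1$, they can instead be represented so that each operation takes $\Oh(\Delta^3)$ time.
\end{lemma}

We prove this in Section~\ref{sec:proofs}, and count operations until then.

Given a sorted list of routes on one side, to \emph{filter} it is to keep those routes that beat all the others at some point. By Observation~\ref{obs:beats}(a), the routes behave like lines sorted by slope. The usual stack algorithm for the upper envelope therefore filters a list with a linear number of operations.

\subsection{Base case}\label{sec:base}

To process one cell, concatenate the list of its left side and the list of its bottom side. If the result is not empty, find the route $\omega$ that beats all others in it at the corner. Extend the routes $\sigma\preceq\omega$ to the top side, and the routes $\sigma\succeq\omega$ to the right side. Only $\omega$ is extended twice.

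The \emph{sweep} of $(W,S)$ applies this rule to every cell of $W$, each after its left and lower neighbours, and never filters. At any moment, the sides whose lists are available and not yet used form a staircase from the top left to the bottom right of $W$. We call it the \emph{front}.

\begin{lemma}\label{lem:sweep}
In the sweep, the list of each side contains all visible routes on that side, and $\omega$ is always the champion. Read along any front, the lists are sorted by origin, contain a descendant of every member of $S$, and have total length at most $|S|+|W|$.
\end{lemma}

\begin{proof}
Assume the first claim for the input sides of a cell. By Observation~\ref{obs:mono}(a), their lists contain the champion, which is therefore $\omega$. They also contain every route $\sigma$ with a visible one-step extension. If $\sigma\succ\omega$, then $\omega$ beats $\sigma$ on the whole top side, by Observation~\ref{obs:beats}(a). If $\sigma\prec\omega$, then $\omega$ beats $\sigma$ on the whole right side. So no visible extension is omitted.

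Along the front, the sequence of origins is initially $S$. Processing a cell changes it only by repeating one entry in place. This gives the remaining claims.
\end{proof}

A window of one cell is thus solved with $\Oh(|S|+1)$ operations, by sweeping it and filtering both output lists. Sweeping the whole grid takes $\Oh(mn^2)$ operations, which already gives a polynomial algorithm. From now on, sweeps of larger windows occur only in proofs.

\subsection{Propagation step}\label{sec:prop}

Suppose that the cells entered by descendants of $S$ are labelled with members of $S$. The \emph{default track} of $\sigma\in S$ starts at the last side of $\sigma$ and continues to an output side of $W$. It leaves a cell through the top if $\sigma$ comes before the label of that cell in $S$, and through the right otherwise. The lists of the sweep are sorted by origin, so Lemma~\ref{lem:sweep} has the following consequence.

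\begin{observation}\label{obs:default}
Label the cells by their owners. If $\sigma\in S$ owns no cell, then the sweep extends it along its default track $T$ only. Hence $\sigma T$ is its only descendant that can be visible on an output side of $W$.
\end{observation}

\begin{lemma}\label{lem:tracks}
Given the labels, the default tracks of all members of $S$ can be built with $\Oh(|S|+|W|\log n)$ operations.
\end{lemma}

Fix an integer $\beta\ge2$, to be chosen later. We give two mutually recursive procedures, both of which solve the subproblem passed to them. The first reduces the size of the window, and the second reduces the size of the family.

\paragraph{$\Divide(W,K)$.}
If $W$ is one cell, use the base case. Otherwise let $i$ be least such that $W$ has at most $\beta^i$ rows and at most $\beta^i$ columns. Cut $W$ into a grid of at most $\beta\times\beta$ subwindows, each with at most $\beta^{i-1}$ rows and columns. Call \Solve{} on the subwindows, one antidiagonal after another, starting at the bottom left. The family of a subwindow consists of the members of $K$, and of the routes returned by earlier calls, that end at its input sides. Each route carries its origin in $K$.

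\paragraph{$\Solve(W,S)$.}
If no side has more than two members of $S$, return $\Divide(W,S)$. Otherwise do the following.
\begin{enumerate}
\item On each side, select the routes in odd positions and the last route. Let $S'$ be the selected family, and call $\Solve(W,S')$.
\item Label the cells by their owners for $S'$. Each $\sigma\in S\setminus S'$ has a predecessor $\sigma^-$ and a successor $\sigma^+$ on its side, and both belong to $S'$. Let $T$ be the default track of $\sigma$. \emph{Mark} $\sigma$ if $\sigma T$ beats $\sigma^-T$ everywhere, or beats $\sigma^+T$ everywhere.
\item Let $K$ consist of the owners for $S'$ and the marked routes. Call $\Divide(W,K)$.
\item Label the cells by their owners for $K$, and extend each member of $S\setminus K$ along its default track. On each output side, merge these extensions by origin with the list from step~3, and filter. Return the filtered lists and the owners for $K$.
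\end{enumerate}

The labels in step~2 exist because $S'$ and $S$ occupy the same sides. By Observation~\ref{obs:beats}(a), the test in that step needs evaluations only at the two ends of a side. The next lemma is the central one. We prove it, and Lemma~\ref{lem:tracks}, in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:mark}
The family $K$ contains every owner for $S$, and $|K|\le3|W|+2\lambda(W,S)$.
\end{lemma}

\begin{lemma}
Both procedures are correct.
\end{lemma}

\begin{proof}
Assume that the recursive calls are correct. In \Divide{}, a route that is visible or a champion for $K$ in a subwindow reaches that subwindow as a visible route, by Observation~\ref{obs:mono}(a). Inductively, it descends from the family of the subwindow. All descendants of that family descend from $K$. So the two families have the same visible routes and champions in the subwindow.

In \Solve{}, the families $K$ and $S$ have the same champions, by Lemma~\ref{lem:mark} and Observation~\ref{obs:mono}(b). Consider a route that is visible for $S$ on an output side. If its origin is in $K$, then it is returned in step~3. Otherwise it is built in step~4, by Observation~\ref{obs:default}.

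It remains to check that the merged lists are sorted by $\prec$. Since the champions agree, every list in the sweep of $K$ is contained in the corresponding list in the sweep of $S$. The latter also contains the default extensions, and it is sorted both by $\prec$ and by origin. Merging by origin thus gives the right order, and filtering leaves exactly the visible routes.
\end{proof}

\subsection{Running time analysis}\label{sec:time}

The initial call is to \Divide{}, on the whole grid and the family containing only the empty route. By Lemma~\ref{lem:count} below, family sizes grow by at most $mn$ at each of the $\Oh(\log n)$ levels of windows. Every family therefore has size $n^{\Oh(1)}$.

\begin{lemma}\label{lem:solve}
Including its recursive calls on the same window, $\Solve(W,S)$ makes $\Oh(\log n)$ calls to \Divide{}, each with at most $4|W|+2\lambda(W,S)$ routes. Outside these calls it uses $\Oh(|S|+|W|\log^2n)$ operations.
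\end{lemma}

\begin{proof}
Step~1 replaces a list of length $k>2$ by one of length $\lfloor k/2\rfloor+1$, which at least halves $k-2$. The window has at most $2|W|$ input sides. So there are $\Oh(\log n)$ nested families, of total size $\Oh(|S|+|W|\log n)$, and the last has at most $4|W|$ members. By Observation~\ref{obs:mono}(b), none has more than $\lambda(W,S)$ lost members. Apply Lemmas~\ref{lem:tracks} and~\ref{lem:mark} to each of them.
\end{proof}

\subsection{Bounding the number of routes}\label{sec:count}

A single subwindow may lose many routes. The total loss is small, because each cell creates at most one new route.

\begin{lemma}\label{lem:count}
Let $(W_1,S_1),(W_2,S_2),\dots$ be the subproblems of $\Divide(W,K)$. Then $|S_k|\le|K|+|W|$ for all $k$, and
\[
\sum_k\lambda(W_k,S_k)\le|K|+|W|,\qquad \sum_k|S_k|\le2\beta\,(|K|+|W|).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sweep}, the sweep of $(W_k,S_k)$ ends with at most $|S_k|+|W_k|$ routes. These include all visible routes on the output sides, and at least one invisible route for each lost member. So solving this subproblem increases the number of routes on the front by at most $|W_k|-\lambda(W_k,S_k)$. That number starts at $|K|$ and is never negative, which bounds the first sum. It also never exceeds $|K|+|W|$. The families on one antidiagonal of subwindows are disjoint parts of one front, and there are fewer than $2\beta$ antidiagonals.
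\end{proof}

\begin{theorem}\label{thm:main}
The weighted edit distance of two run-length encoded strings with $m\le n$ runs can be computed deterministically in time
\[
mn\cdot\sqrt n\cdot2^{\Oh(\sqrt{\log n\log\log n})}.
\]
If all costs are at most $\Delta$, for an integer $\Delta\ge1$, the factor $\sqrt n$ can be replaced by $\Delta^3$.
\end{theorem}

\begin{proof}
Let $c_i$ be least such that each call $\Divide(W,K)$ with at most $\beta^i$ rows and columns uses at most $c_i(|K|+|W|)$ operations. Then $c_0=\Oh(1)$. By Lemma~\ref{lem:solve}, the number of operations in a call at level $i$ is at most
\[
\sum_k\Oh\Bigl(|S_k|+|W_k|\log^2n+c_{i-1}\bigl(|W_k|+\lambda(W_k,S_k)\bigr)\log n\Bigr).
\]
Lemma~\ref{lem:count} gives $c_i=\Oh(\beta+\log^2n+c_{i-1}\log n)$. Hence $c_i\le\beta\,(C\log n)^{i+2}$ for a constant $C$. Choose $\log\beta=\lceil\sqrt{\log n\log\log n}\,\rceil$ and $i=\lceil\log_\beta n\rceil$. The initial call then uses $mn\cdot2^{\Oh(\sqrt{\log n\log\log n})}$ operations.

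By Lemma~\ref{lem:formula}, we obtain $\OPT$ by evaluating the visible routes on the top side of cell $(m,n)$ at its corner. Lemma~\ref{lem:ops} converts the number of operations into the stated times.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:ops}, \ref{lem:tracks} and~\ref{lem:mark}}\label{sec:proofs}

We begin with the two combinatorial lemmas, which do not depend on how tracks are stored. Sections~\ref{sec:thr} to~\ref{sec:int} prove Lemma~\ref{lem:ops}.

\subsection{Marked routes}

\begin{proof}[Proof of Lemma~\ref{lem:mark}]
Let $\sigma$ be an owner for $S$. If $\sigma\in S'$, then it is an owner for $S'$, by Observation~\ref{obs:mono}(b). Otherwise it is an owner for $S'\cup\{\sigma\}$, and we show that it is marked. Let $T$ be its track in step~2.

Run the sweep of $S'\cup\{\sigma\}$, and let $B$ be the first cell owned by $\sigma$. All earlier owners belong to $S'$, so they agree with the labels in step~2. Until this moment, $\sigma$ has therefore been extended along $T$ only. So the champion of $B$ is $\sigma T_0$, where $T_0$ is the part of $T$ before $B$. In particular, $\sigma T_0$ beats both $\sigma^-T_0$ and $\sigma^+T_0$ at the corner of $B$. Note that $\sigma^-T_0\prec\sigma T_0\prec\sigma^+T_0$.

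Suppose that $T$ leaves $B$ through the top. The corner is the last point of that side, so $\sigma T_0$ beats $\sigma^+T_0$ on all of it, by Observation~\ref{obs:beats}(a). By Observation~\ref{obs:beats}(b), $\sigma T$ beats $\sigma^+T$ everywhere. If instead $T$ leaves through the right side, the corner is the first point of that side. The same argument then shows that $\sigma T$ beats $\sigma^-T$ everywhere. In both cases $\sigma$ is marked.

For the size bound, charge each marked $\sigma$ to a neighbour $\rho\in\{\sigma^-,\sigma^+\}$ such that $\sigma T$ beats $\rho T$ everywhere. We claim that $\rho$ is an owner for $S'$ or is lost for $S$.

Suppose that $\rho$ is not an owner for $S'$. Then neither $\sigma$ nor $\rho$ is a label in step~2. They are consecutive in $S$ and end at the same side, so $T$ is also the default track of $\rho$. A descendant of $\rho$ that is visible for $S$ on an output side is also visible for $S'$. By Observation~\ref{obs:default}, it must be $\rho T$. But $\sigma T$ beats $\rho T$ everywhere, so $\rho$ is lost.

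There are at most $|W|$ owners for $S'$, and each route is charged at most twice. Thus $|K|\le|W|+2(|W|+\lambda(W,S))$.
\end{proof}

\subsection{Default tracks}

\begin{proof}[Proof of Lemma~\ref{lem:tracks}]
Assign to each side the members of $S$ whose default tracks use it. Along the input sides of $W$, these sets are consecutive intervals of $S$, some possibly empty. A cell takes the union of two consecutive intervals and splits it at its label. So the sets along every front are consecutive intervals, and we can compute all their endpoints in $\Oh(|W|)$ time.

A track has at most one step in each antidiagonal of cells. The members of $S$ that take a given step form an interval, namely the intersection of the intervals of its two sides. For an antidiagonal with $k$ cells, the map from $\sigma$ to its step there, or to the empty track, is therefore described by $\Oh(k)$ intervals.

Combine these maps in a balanced binary tree over the antidiagonals. At each node, overlay the two partitions of $S$ and perform one concatenation for each resulting interval. The number of intervals is at most the sum of the numbers at the two children. Each of the $\Oh(\log n)$ levels thus uses $\Oh(|W|)$ operations. Finally, give each member of $S$ a pointer to its track at the root.
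\end{proof}

\subsection{A threshold formula for the gain}\label{sec:thr}

Fix a route $\sigma$ and a point $u$. Write $\len(R)$ for the length of a run $R$, with $u$ as the length of the open run. View the runs of $\sigma$ as vertices and its cells as edges. Starting from column~1, each step adds one edge and one new vertex, so this graph is a tree. There are therefore unique \emph{heights} $\eta(R)$ such that column~1 has height $0$ and
\[
\eta(J)-\eta(I)=g_B\qquad\text{for every cell $B$ of $\sigma$, with column $I$ and row $J$.}
\]

By linear programming duality, $F_\sigma(u)$ is the minimum of $\sum_R\len(R)\pi(R)$ over \emph{prices} $\pi\ge0$ with $\pi(I)+\pi(J)\ge g_B$ on every cell. Substitute $y(I)=\eta(I)+\pi(I)$ for columns and $y(J)=\eta(J)-\pi(J)$ for rows. The constraints become
\begin{equation}\label{eq:dual}
y(I)\ge\eta(I),\qquad y(J)\le\eta(J),\qquad y(I)\ge y(J)\ \text{ on every cell.}
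\end{equation}

For $\theta\in\mathbb R$, a \emph{$\theta$-assignment} gives each run a bit, subject to three rules. Columns with $\theta<\eta(I)$ get $1$. Rows with $\theta\ge\eta(J)$ get $0$. In each cell, the bit of the column is at least the bit of the row. The \emph{weight} of the assignment is the total length of the columns with bit $1$ and $\theta\ge\eta(I)$, and of the rows with bit $0$ and $\theta<\eta(J)$.

Let $\mu(\theta)$ be the minimum weight. Let $\eta_{\min}$ and $\eta_{\max}$ be the extreme heights. Outside $[\eta_{\min},\eta_{\max})$ we have $\mu(\theta)=0$, as witnessed by the all-one or the all-zero assignment.

\begin{lemma}\label{lem:threshold}
For each $\theta$ there is a coordinatewise least optimal $\theta$-assignment, and it is non-increasing in $\theta$. Moreover, $F_\sigma(u)=\int\mu(\theta)\,d\theta$.
\end{lemma}

\begin{proof}
Giving $1$ to all columns and $0$ to all rows is always allowed. The weight of a $\theta$-assignment $\xi$ equals $\sum_I\len(I)\xi(I)-\sum_J\len(J)\xi(J)$ plus a term that depends only on $\theta$. Let $\theta\le\theta'$, and let $\xi$ and $\xi'$ be optimal for $\theta$ and $\theta'$. Then $\xi\vee\xi'$ is a $\theta$-assignment and $\xi\wedge\xi'$ is a $\theta'$-assignment. By linearity their weights sum to $\mu(\theta)+\mu(\theta')$, so both are optimal. Taking $\theta=\theta'$ shows that a least optimal assignment exists, and taking $\theta<\theta'$ shows monotonicity.

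If $y$ satisfies~\eqref{eq:dual}, then giving bit $1$ to the runs with $y(R)>\theta$ is a $\theta$-assignment. Run $R$ contributes to its weight on an interval of thresholds of length $\pi(R)$. The integral of the weight is thus the dual objective, and so $F_\sigma(u)\ge\int\mu$.

Conversely, let $y^*(R)$ be the first $\theta\ge\eta_{\min}$ at which the least optimal assignment gives $R$ bit $0$. This exists and is at most $\eta_{\max}$, since that assignment is a right-continuous step function of $\theta$ and is zero at $\eta_{\max}$. The three rules show that $y^*$ satisfies~\eqref{eq:dual}. By monotonicity, $y^*$ induces an optimal assignment at every threshold, so equality holds.
\end{proof}

\subsection{Concatenation and evaluation}

A step that leaves through the top \emph{finishes} its row, and a step that leaves through the right finishes its column. Every run of a route, except the open one, is finished exactly once.

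The \emph{summary} of a track measures heights relative to the run of its first side. It stores the height of the run of its last side and the sorted heights of the runs it finishes, which we call its \emph{breakpoints}. It also stores a $2\times2$ matrix $M(\theta)$, indexed by the bits of the runs of its first and last sides. An entry is the minimum weight of the finished runs, subject to the rules for those runs and for the cells of the track. It is $\infty$ if the bits are infeasible.

The matrix is a right-continuous step function that changes only at breakpoints. We store it with prefix integrals of its entries, counting $\infty$ as zero. An entry can then be looked up, or integrated over a bounded interval on which it is finite, in $\Oh(\log n)$ time.

Two consecutive tracks share only the run of their common side. The matrix of their concatenation is therefore the min-plus product of their matrices, after shifting the thresholds of the second by the stored height. So two summaries can be merged in time linear in their numbers of steps.

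We represent a track as a list of pointers to summaries of consecutive \emph{chunks}. Each chunk has at most $\lceil\sqrt n\,\rceil$ steps, and any two adjacent chunks together have more. A track has fewer than $2n$ steps, hence $\Oh(\sqrt n)$ chunks. To concatenate, copy the two lists, and merge the two chunks at the seam if they fit into one. This takes $\Oh(\sqrt n)$ time.

To evaluate a route, first compute the shifts of its chunks by prefix sums. Call the sides that delimit the chunks \emph{junctions}, and treat the open run as one more chunk, attached to the last junction. It suffices to find $y^*$ at the junctions. Indeed, on $[\eta_{\min},\eta_{\max})$ the least optimal assignment then selects a known entry of each matrix on each of at most three intervals. The integrals of these entries sum to $F_\sigma(u)$, by Lemma~\ref{lem:threshold}.

We maintain \emph{groups} of consecutive junctions. Each group has an interval $(a,b]$ that contains $y^*$ for all its members, while the at most two neighbouring junctions are known to have $y^*\le a$ or $y^*>b$. For $\theta\in[a,b)$, the bits of these neighbours are thus known. We can then find the bits of the group by a forward and a backward min-plus pass over the chunks touching it. A junction gets $0$ exactly if some optimal solution gives it $0$. For a group of $k$ junctions this takes $\Oh(k\log n)$ time.

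Begin with one such computation on all junctions at $\theta=\eta_{\min}$. Junctions with bit $0$ have $y^*=\eta_{\min}$. The maximal stretches of the others form groups with interval $(\eta_{\min},\eta_{\max}]$.

In each round, every group considers the breakpoints in $(a,b)$ of the chunks touching it. If there are none, its bits are constant on $[a,b)$, so all its members have $y^*=b$. Otherwise, take the median of these breakpoints in each chunk, weighted by their number in that chunk, and let $\theta$ be the weighted median of the medians. Compute the bits at $\theta$. Maximal stretches with bit $0$ become groups with interval $(a,\theta]$, and those with bit $1$ become groups with interval $(\theta,b]$.

A new group considers at most three quarters as many breakpoints as its parent. So there are $\Oh(\log n)$ rounds, each taking $\Oh(\sqrt n\log n)$ time in total. Evaluation takes $\Oh(\sqrt n\log^2n)$ time.

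\subsection{Intersection, and bounded costs}\label{sec:int}

To intersect $\sigma$ and $\tau$, compare them at both ends of their side. If the same route wins twice, we are done. Otherwise we maintain an interval $[u_1,u_2]$ with different winners at its ends, and shrink it until both gain functions are linear on it.

For $\sigma$, let $\mu_0(\theta)$ and $\mu_1(\theta)$ be the minimum weights of the finished runs when the open run has bit $0$ and bit $1$. They can be computed in $\Oh(\sqrt n\log n)$ time. If the open run is a column of height $\eta$, then Lemma~\ref{lem:threshold} reads
\[
F_\sigma(u)=\int_{\theta<\eta}\mu_1(\theta)\,d\theta+\int_{\theta\ge\eta}\min\{\mu_0(\theta),\,\mu_1(\theta)+u\}\,d\theta .
\]
So $F_\sigma$ can change slope only at the values $\kappa(\theta)=\mu_0(\theta)-\mu_1(\theta)$ with $\theta\ge\eta$. The least optimal assignment gives the open run bit $1$ exactly when $u<\kappa(\theta)$. The monotonicity argument of Lemma~\ref{lem:threshold} is valid for every real $u$, so $\kappa$ is monotone. If the open run is a row, then in the same way the slope changes lie among the values of the monotone function $\kappa=\mu_1-\mu_0$ on $\theta<\eta$.

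Every value of $\kappa$ is attained at a height or at $\eta_{\min}-1$. We search the relevant range of these thresholds with weighted-median pivots, as above. At a pivot $\theta$, compute $\kappa(\theta)$. If it lies in $(u_1,u_2)$, compare the two routes there and move one end of the interval to it. Now $\kappa(\theta)\notin(u_1,u_2)$, so by monotonicity we may discard $\theta$ and all thresholds on one side of it. After $\Oh(\log n)$ pivots, $F_\sigma$ is linear on $[u_1,u_2]$. Repeat for $\tau$ and solve one linear equation. The total time is $\Oh(\sqrt n\log^3n)$.

Finally, suppose that all costs are at most $\Delta$, so that all gains are at most $2\Delta$. By total unimodularity, there are optimal prices in $\{0,\dots,2\Delta\}$. Represent a whole track by one matrix, indexed by the prices of the runs of its first and last sides. An entry is the minimum of $\sum\len(R)\pi(R)$ over the finished runs, subject to the constraints of the cells. Concatenation is a min-plus product. Each $F_\sigma$ is an explicit minimum of $\Oh(\Delta)$ linear functions. All three operations take $\Oh(\Delta^3)$ time by brute force. This completes the proof of Lemma~\ref{lem:ops}.

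\section{Lower bound}\label{sec:lower}

In the Negative Triangle problem, we are given a graph on $N$ nodes with integer edge weights of absolute value $N^{\Oh(1)}$. We must decide whether some triangle has negative total weight.

\begin{theorem}\label{thm:lower}
Negative Triangle reduces in $\Oh(N^{12/5})$ time to one instance of weighted edit distance with $\Oh(N^{6/5})$ runs. The run lengths and costs are polynomially bounded, and the costs form a metric on the alphabet together with the gap symbol. Consequently, for $0<\delta\le1/2$, an $\Oh(n^{5/2-\delta})$ time algorithm for strings with at most $n$ runs solves Negative Triangle in $\Oh(N^{3-6\delta/5})$ time.
\end{theorem}

In our instance, an optimal alignment first chooses an offset between the two strings. This selects an edge of the graph and a block of candidates for the third node. The alignment then uses or skips each of a series of single symbols. These choices add up the positive parts of prescribed numbers, which reveals whether some candidate completes a suitable triangle.

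\subsection{Triangles as sums of positive parts}

Negate the weights, so that we seek a positive triangle. Let $s=\lceil2N^{3/5}\rceil$ and $r=s^2$. Split the nodes into blocks of size $s$, padding with isolated nodes. Give loops and missing edges a weight so negative that they occur in no positive triangle, and let $U\ge1$ bound all absolute weights.

There are $\lceil N/s\rceil^3\le r$ ordered triples of blocks. Repeating triples if necessary, we obtain $s\times s$ matrices $A_t,B_t,C_t$ for $0\le t<r$. We must decide whether $A_t[i,e]+B_t[e,j]+C_t[i,j]>0$ for some $t,i,j,e$.

Write each $a\in\{0,\dots,r^2-1\}$ as $a=tr+js+e$, and each $c\in\{0,\dots,r-1\}$ as $c=is+k$, where $0\le i,j,k,e<s$. Define
\[
E_c(a)=4U(k-e)+A_t[i,k]+B_t[e,j]+C_t[i,j],\qquad H(a)=\sum_{c\,:\,k>e}E_c(a),
\]
and put $E_r(a)=0$. The number $E_c(a)$ is positive if $k>e$ and negative if $k<e$. Hence
\begin{equation}\label{eq:tri}
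\sum_{c<r}\max\{0,E_c(a)\}-H(a)=\sum_i\max\{0,\ A_t[i,e]+B_t[e,j]+C_t[i,j]\}.
\end{equation}
So a positive triangle exists if and only if~\eqref{eq:tri} is positive for some $a$. All values $H(a)$ can be computed in $\Oh(r^2)$ time, from the column sums of each $C_t$ and the suffix sums of the column sums of each $A_t$.

Let $P=r^2$ and $D=r^3$. For $0\le c<r$, let $f_c$ be the continuous function on $[0,D]$ with $f_c(0)=0$ and slope $E_c(a)-E_{c+1}(a)$ on each interval $[ar,(a+1)r]$. We count the residue classes modulo $P$ in which it can change slope.
\begin{itemize}
\item If $k<s-1$, the slope depends only on $t$. It changes only at multiples of $P$, which form one class.
\item If $k=s-1$ and $i<s-1$, the slope depends only on $t$ and $j$. It changes only at multiples of $sr$, which form $s$ classes.
\item If $c=r-1$, the slope changes only at multiples of $r$, which form $r$ classes.
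\end{itemize}
Summed over all $c$, this gives at most $3r$ classes.

We need one more function $f_*$ on $[0,D]$, linear between consecutive integers. For $0\le a<r^2$, put
\[
f_*(ar)=-H(a)-\sum_cf_c(ar)=-H(a)-r\sum_{a'<a}E_0(a').
\]
At all other integers, $f_*$ takes one fixed, polynomially bounded integer value below $-\sum_c\max|f_c|$. It changes slope only at integers congruent to $-1$, $0$ or $1$ modulo $r$, which form $3r$ classes modulo $P$. Altogether, our functions have $\Oh(r^2)$ slope changes, and we can list them in $\Oh(r^2)$ time.

\subsection{The strings}

The string $X$ consists of $\Oh(r)$ runs of length $P$ with distinct symbols, numbered from $0$. Its exact length is fixed below. The string $Y$ is built from the following gadgets.

\begin{lemma}\label{lem:gadget}
Let $f$ be continuous and piecewise linear on $[0,D]$, with integer values at integers. Suppose that it changes slope only at integers whose residues modulo $P$ lie in a non-empty set $\Omega$. Let $\ell\ge0$ be a multiple of $P$ with $\ell+2P|\Omega|+D\le|X|$.

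Then there is a string $G$ of new symbols, with length $2P|\Omega|$ and at most $3|\Omega|$ runs, and there are integer scores between its symbols and those of $X$, with the following property. For every integer $x\in[0,D]$, pairing $G$ with the substring of $X$ that starts after position $\ell+x$ has total score $Pf(x)$. The construction takes $\Oh(r|\Omega|)$ time.
\end{lemma}

\begin{proof}
Write $f$ as an affine function plus integer multiples of the functions $\max\{0,x-v\}$, one for each slope change $v$. Group the terms by the residue of $v$, and add the affine part to any one group. This gives $f=\sum_{\omega\in\Omega}\varphi_\omega$, where $\varphi_\omega$ is defined on $\mathbb R$ and is linear between consecutive integers congruent to $\omega$.

For each $\omega$, let $o\in\{0,\dots,P-1\}$ be congruent to $-\omega$. Append to $G$ a piece consisting of $o$ padding symbols, $P$ copies of a new symbol, and $P-o$ padding symbols. Padding always scores $0$. Let $\ell'$ be $\ell$ plus the length of the earlier pieces, so that $\ell'$ is a multiple of $P$. Against run $v$ of $X$, the new symbol scores $\varphi_\omega(vP-\ell'-o)$.

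Given $x$, write $\ell'+x+o=vP+w$ with $0\le w<P$. Then $P-w$ copies of the new symbol meet run $v$, and $w$ copies meet run $v+1$. Since $x-w\equiv\omega \pmod P$, their total score is
\[
(P-w)\,\varphi_\omega(x-w)+w\,\varphi_\omega(x-w+P)=P\varphi_\omega(x).
\]
Summing over $\omega$ proves the claim. Each piece has $\Oh(r)$ scores, which are computed in one scan.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Build gadgets $G_*,G_0,\dots,G_{r-1}$ for $f_*,f_0,\dots,f_{r-1}$, taking $\ell$ to be the total length of the earlier gadgets in each case. Their total length $L$ is a multiple of $P$ and is at most $12rP$. Let $|X|=L+D$, so that $X$ has at most $13r$ runs. With a further symbol $\#$, set
\[
Y=\#^{D-r}\ G_*\ \#\ G_0\ \#\ G_1\ \cdots\ \#\ G_{r-1}\ \#^{D}.
\]
This string has $\Oh(r)$ runs.

Let $Z$ be one more than $2|X|$ times the largest absolute score. Pairing a symbol of $X$ with $\#$ gains $Z$. Pairing it with a gadget symbol gains $2Z$ plus the score. The coefficient of $Z$ in the gain of an alignment is at most $|X|+L$. Equality holds exactly when all of $X$ and all gadget symbols are paired, and we then call the alignment \emph{full}. By the choice of $Z$, every full alignment is better than every alignment that is not full.

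The gain of a full alignment is determined by the number $d\in\{0,\dots,D-r\}$ of paired symbols in the first run of $Y$, and by bits $z_c$ that say whether the $\#$ before $G_c$ is paired. Every choice of $d$ and $z$ is possible, since the last run takes the remaining $D-d-\sum_cz_c\in[0,D]$ symbols of $X$. By Lemma~\ref{lem:gadget}, the gain is
\[
Z(|X|+L)+P\Bigl[f_*(d)+\sum_cf_c(d+z_0+\dots+z_c)\Bigr].
\]
If $r$ does not divide $d$, the bracket is negative. If $d=ar$, all arguments lie in $[ar,(a+1)r]$, so the bracket equals
\[
-H(a)+\sum_c\bigl(E_c(a)-E_{c+1}(a)\bigr)(z_0+\dots+z_c)=-H(a)+\sum_cz_cE_c(a).
\]
Its maximum over $z$ is~\eqref{eq:tri}. Hence $\OPT>Z(|X|+L)$ if and only if there is a positive triangle.

It remains to realise the gains by metric costs. Let $\Gamma$ be the largest gain. Insertions and deletions cost $\Gamma$. A substitution between a symbol of $X$ and a symbol of $Y$ costs $2\Gamma$ minus their gain, in either direction. All other substitutions of distinct symbols cost $\Gamma$, and keeping a symbol is free. The two strings have no symbol in common, so this is consistent. All non-zero distances lie in $[\Gamma,2\Gamma]$, so the triangle inequality holds.

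All numbers are polynomial in $N$, and the construction takes $\Oh(r^2)$ time, where $r=\Oh(N^{6/5})$.
\end{proof}

\section{Conclusion}

The weighted edit distance of run-length encoded strings can be computed in $n^{5/2+o(1)}$ time, independently of the run lengths. A polynomial improvement carries over to Negative Triangle, and a near-quadratic algorithm would solve that problem in $N^{12/5+o(1)}$ time.

Three questions remain. First, the factor $n^{o(1)}$ comes from solving each window $\Oh(\log n)$ times at every level, and it may be possible to make it polylogarithmic. Second, our lower bound uses a large alphabet, so a constant alphabet with large costs may admit a faster algorithm. Third, we do not handle affine gap penalties. The exchange of segments in Lemma~\ref{lem:order} can open additional gaps, so that model needs a different argument.

\end{document}
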